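\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\id}{\mathrm{id}}
\newcommand{\trid}{\triangleright}
\newcommand{\ndZ}{\mathbb{Z}}
\newcommand{\fie}{\Bbbk}
\newcommand{\NA}{\mathfrak{B}}

\begin{document}

\title[Nichols algebras of subexponential growth]{Nichols algebras of group type with subexponential growth in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an algebraically closed field of any characteristic, only finitely many elementary Nichols algebras of rank greater than one have subexponential growth. Their number and their rank are bounded by an absolute constant. In particular, the conjectured list of finite-dimensional elementary Nichols algebras is complete up to finitely many exceptions in every characteristic. We also show that the growth rate of a Nichols algebra over a large indecomposable conjugacy class is at least a fixed power of the size of the class, whatever the cocycle and the field.
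\end{abstract}

\maketitle

\section{Introduction}

A classification problem changes its nature once the sporadic objects are known to be finite in number. For Nichols algebras over nonabelian groups, a short list of sporadic examples has resisted all attempts to extend it for many years. These algebras are the building blocks of pointed Hopf algebras in the lifting method of Andruskiewitsch and Schneider \cite{AS}, and one wants to know which of them are finite-dimensional, or at least of finite Gelfand--Kirillov dimension.

For semisimple Yetter--Drinfeld modules with at least two interacting summands, the finite-dimensional Nichols algebras over nonabelian groups were classified by Heckenberger and Vendramin \cite{HV2,HV3}, over any field. The case of one summand is harder. Following \cite{HLV2}, a Yetter--Drinfeld module $V$ over a group $G$ and its Nichols algebra $\NA(V)$ are called \textit{elementary} if $V$ is finite-dimensional and absolutely irreducible and its support generates $G$. The \textit{rank} is $\dim V$. Gra\~na, Heckenberger and Vendramin \cite{GHV} classified the elementary Nichols algebras with many quadratic relations, and discovered an example which exists only in characteristic two. Heckenberger, Lochmann and Vendramin \cite{HLV1,HLV2} studied cubic relations, found two more examples, and conjectured that the list in Table~\ref{tab:known} is complete over every field.

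\begin{table}[ht]
\caption{The known finite-dimensional elementary Nichols algebras of rank $>1$, see \cite[Table 1]{GVV}}
\label{tab:known}
\begin{tabular}{|r|l|}
\hline
Rank & Dimensions\\
\hline
3 & $12$; $432$ (characteristic $2$)\\
4 & $72$ (characteristic $\ne2$); $36$ (characteristic $2$); $5184$\\
5 & $1280$ (two examples)\\
6 & $576$ (three examples)\\
7 & $326592$ (two examples)\\
10 & $8294400$ (two examples)\\
\hline
\end{tabular}
\end{table}

Without assumptions on the relations, the main advances concern characteristic zero. Heckenberger, Meir and Vendramin \cite{HMV} treated prime rank, and Andruskiewitsch, Heckenberger and Vendramin \cite{AHV} treated solvable groups. The transpositions of $\mathbb{S}_n$ with $n\ge6$ were recently settled in \cite{FK6}. All three papers reduce modulo a prime chosen according to the group, a step which is not available when the characteristic is already positive. Many conjugacy classes of simple groups have been excluded by means of decomposable subracks, see \cite{AFGV,AC} and the references there. To our knowledge, the literature contains no bound on the rank of a finite-dimensional elementary Nichols algebra, in any characteristic.

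Our main result is Theorem~\ref{thm:main}. It states that there is an absolute constant $C$ with the following property: \textit{over any algebraically closed field, at most $C$ elementary Nichols algebras of rank greater than one have subexponential growth, and each of them has rank at most $C$.} Thus the conjecture above holds up to finitely many exceptions in every characteristic. The same finiteness holds for finite Gelfand--Kirillov dimension.

The key step is Theorem~\ref{thm:growth}. If $V$ is supported on a conjugacy class $X$ which generates the group, and $d=\#X$ is larger than an absolute constant, then
\[
\dim\NA_{2n+1}(V)\ge d^{\,n/15}\qquad\text{for all }n\ge0.
\]
There is no assumption on the group, the field or the cocycle, and the braiding need not even come from a group action.

The proof exhibits a large invertible submatrix of the quantum symmetrizer. Each of its nonzero blocks comes from a single permutation, so nothing can cancel. The submatrix is produced by a structure on the rack which we call a \textit{relay}. Theorem~\ref{thm:racks} says that every large class has a quotient with a wide relay. Triangularity arguments for the symmetrizer are familiar from the theory of Lyndon words in diagonal type \cite{Ro}. The related strategy of proving infinite-dimensionality through point modules is discussed in \cite{GVV}.

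We do not prove the full conjecture: our constant is effective, but enormously larger than $10$. The classification of finite simple groups enters once, through a theorem of Liebeck and Saxl \cite{LS}.

\section{Racks}

\subsection{Generalities}

Let $G$ be a group and let $X\subseteq G$ be a finite subset which is stable under conjugation and generates $G$. We write $g\trid x=gxg^{-1}$. This makes $X$ a rack. The \textit{inner group} $\Inn X$ is the image of $G$ in the symmetric group of $X$, and we use the same letter for an element of $G$ and its image in $\Inn X$. A \textit{quotient} of $X$ is the image of $X$ under a surjective group homomorphism defined on $G$.

\subsection{Readings and relays}

Let $w=(w_1,\dots,w_n)\in X^n$ be a word. To \textit{remove} its $j$-th letter means to replace $w$ by
\begin{equation}\label{eq:remove}
(w_1,\dots,w_{j-1},\;w_j\trid w_{j+1},\dots,w_j\trid w_n).
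\end{equation}
A \textit{reading} of $w$ is a choice of $n$ successive removals, so $w$ has $n!$ readings. The \textit{output} of a reading is the sequence of the removed letters, each recorded as it stands at the moment of its removal.

\begin{defn}\label{def:relay}
Let $R\ge1$. A \textit{relay of width $R$} on $X$ consists of two subsets $P,M\subseteq X$, a non-empty set $\Sigma\subseteq\Inn X\times X$ of \textit{states}, and for each state $(g,m)$ a set of at least $R$ pairs $(y,z)\in X\times X$, the \textit{steps} at $(g,m)$. All steps are required to satisfy the following, where $gM=g\trid M$.
\begin{enumerate}
\item[(S1)] $m,z\in P$, while $m\trid z\notin P$ and $m\trid(y\trid z)\notin P$.
\item[(S2)] $m,\ z^{-1}\trid m\in gM$, while $y,z\notin gM$.
\item[(S3)] $(mzg,\,m\trid y)\in\Sigma$. We say that the step \textit{leads} to this state.
\item[(S4)] If $(y',z')$ is another step at $(g,m)$, then $z\notin\{y',z'\}$.
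\end{enumerate}
\end{defn}

A \textit{path} of length $n$ is a sequence of $n$ steps, each taken at the state to which the previous one leads. To a path $\pi$ of length $n$ starting at $(g,m)$ we attach two words $w(\pi),s(\pi)\in X^{2n+1}$. If $n=0$, let $w(\pi)=s(\pi)=(m)$. If $\pi$ is a step $(y,z)$ followed by a path $\pi'$, and $w(\pi')=(m\trid y,v_1,\dots,v_k)$, let
\begin{align*}
w(\pi)&=\big(m,\,y,\,z,\,(mz)^{-1}\trid v_1,\dots,(mz)^{-1}\trid v_k\big),\\
s(\pi)&=\big(z,\,m,\,s(\pi')\big).
\end{align*}
By induction on $n$, all letters of $s(\pi)$ lie in $P$, and all letters of $w(\pi)$ except the first lie outside $gM$.

\begin{lem}\label{lem:unique}
Let $\pi$ and $\rho$ be paths of the same length starting at the same state. The number of readings of $w(\rho)$ with output $s(\pi)$ is $1$ if $\pi=\rho$, and $0$ otherwise.
\end{lem}

\begin{proof}
We use induction on the length, the case of length zero being clear. Let $(g,m)$ be the initial state. Let $\pi$ be $(y,z)$ followed by $\pi'$, and let $\rho$ be $(y',z')$ followed by $\rho'$. Consider a reading of $w(\rho)=(m,y',z',\dots)$ with output $s(\pi)$.

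The first letter removed is equal to $z$. By (S2) it is not in position $1$. After this removal, every letter other than the first is of the form $a$ or $z\trid a$ with $a\notin gM$. None of these is equal to $m$, again by (S2). Hence the second removal takes place in position $1$.

Assume that the first removal took place in a position $\ge4$. Then the word now begins with $m\trid y'$, $m\trid z'$. These two letters are not changed by removals to their right. When the second of them is removed, it is equal to $m\trid z'$ if the first is still present, and to $m\trid(y'\trid z')$ otherwise. By (S1) neither element lies in $P$. This is a contradiction, since all letters of $s(\pi)$ lie in $P$.

Therefore $z\in\{y',z'\}$, and (S4) gives $(y',z')=(y,z)$. Moreover $y\ne z$, because $m\trid z\notin P$, whereas $m\trid y\in P$ by (S3) and (S1). Thus the first removal took place in position $3$. Removing position $3$ and then position $1$ does produce $z,m$, and it leaves the word $w(\rho')$. The claim follows from the induction hypothesis.
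\end{proof}

The following is our main result on racks.

\begin{thm}\label{thm:racks}
There is an absolute constant $C_0$ with the following property. Let $G$ be a group and let $X$ be a finite conjugacy class which generates $G$. If $d=\#X>C_0$, then some quotient of $X$ carries a relay of width $d^{1/15}$.
\end{thm}

\section{The proof of Theorem \ref{thm:racks}}

Throughout this section $X$ is a conjugacy class generating $G$, and $\varepsilon=d^{-1/14}$. We assume that $d$ is larger than a suitable absolute constant. All implied constants are absolute.

\subsection{A dichotomy}

We say that $X$ is \textit{expanding} if for every non-empty proper subset $T\subset X$ there are at least $\varepsilon d$ elements $x\in X$ with $x\trid T\ne T$. The \textit{support} of a permutation is the set of points that it moves.

\begin{thm}[{Liebeck and Saxl \cite{LS}}]\label{thm:LS}
Let $H$ be a primitive permutation group on a finite set $\Omega$. Assume that some non-trivial element of $H$ moves fewer than $\#\Omega/3$ points. Then $\mathbb{A}_N^{\,r}\le H\le\mathbb{S}_N\wr\mathbb{S}_r$ for some $N\ge5$ and $r\ge1$, and $\Omega$ is the set of $r$-tuples of $k$-subsets of $\{1,\dots,N\}$ with the product action, for some $1\le k\le N/2$.
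\end{thm}

\begin{lem}\label{lem:dichotomy}
If $X$ is not expanding, then $X$ has a quotient which is a conjugacy class of $\mathbb{S}_N$ whose elements have support of size $s$, where $2\le s<2\varepsilon N$.
\end{lem}

\begin{proof}
Let $T$ be a non-empty proper subset of $X$ which is stabilized by more than $(1-\varepsilon)d$ elements of $X$. Since $\Inn X$ is transitive, the stabilizer of $T$ lies in a maximal subgroup $L$ of $\Inn X$. Let $H$ be the primitive group induced on $\Omega=\Inn X/L$.

Count the pairs $(x,\omega)\in X\times\Omega$ with $x\omega=\omega$ in two ways. We find that the proportion of $\Omega$ fixed by any given $x\in X$ is equal to the proportion of $X$ which maps into $L$. Hence $x$ moves fewer than $\varepsilon\#\Omega$ points. It acts non-trivially, because $X$ generates $G$. So Theorem~\ref{thm:LS} applies.

An element with non-trivial image in $\mathbb{S}_r$ fixes at most a proportion $1/\binom Nk\le1/5$ of $\Omega$. Therefore $X$ maps into $\mathbb{S}_N^{\,r}$. Thus $H\le\mathbb{S}_N^{\,r}$, and primitivity gives $r=1$.

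Let $\bar x\in\mathbb{S}_N$ be the image of $x$, and let $s\ge2$ be the size of its support. For a uniformly random $k$-subset $S$, the number of points $p\in S$ with $\bar x(p)\notin S$ is at most $k$, and its mean is
\[
s\,\frac{k(N-k)}{N(N-1)}\ge\frac{sk}{2N}.
\]
Hence $\bar x$ moves at least a proportion $s/2N$ of $\Omega$, and so $s<2\varepsilon N$. In particular $\bar x$ has two fixed points, so its $H$-class is a full class of $\mathbb{S}_N$.
\end{proof}

\subsection{The expanding case}

In this subsection we assume that $X$ is expanding. We choose $P$ and $M$ at random. The next lemma makes a union bound over $\Inn X$ possible.

\begin{lem}\label{lem:order}
We have $\#\Inn X\le d^{\,j}$ for some $j\le2\varepsilon^{-1}\log d+1$.
\end{lem}

\begin{proof}
Assume that a subgroup of $G$ has $b\ge2$ orbits on $X$. By averaging, some $x\in X$ fails to stabilize at least $\varepsilon b$ of these orbits. After adjoining $x$ to the subgroup, each of them is merged with another orbit, so at most $(1-\varepsilon/2)b$ orbits remain. Starting with the trivial subgroup, we obtain $x_1,\dots,x_j\in X$, with $j$ as stated, which generate a transitive subgroup. This subgroup contains all conjugates of $x_1$, so it is $G$. An element of $\Inn X$ is therefore determined by the images of $x_1,\dots,x_j$.
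\end{proof}

Let $a,b\in X$ with $a\ne b$. We call $(a,b)$ \textit{heavy} if $x\trid a=b$ for more than $d^{2/3}$ elements $x\in X$. In this case $b$ is a \textit{successor} of $a$, and $a$ is a \textit{predecessor} of $b$. The set of heavy pairs is $G$-stable. Hence all elements have the same number $\delta$ of successors and of predecessors, and $\delta<d^{1/3}$.

If $\delta=0$ let $T(a)=\{a\}$. If $\delta=1$, the successor map is a $G$-equivariant permutation of $X$, and we let $T(a)$ be its cycle through $a$.

\begin{lem}\label{lem:light}
Assume that $\delta\le1$ and let $a\in X$. At least $\varepsilon d$ elements $x\in X$ satisfy $x\trid a\notin T(a)$ and $x^{-1}\trid a\notin T(a)$.
\end{lem}

\begin{proof}
By equivariance, $a$ commutes with all elements of $T(a)$. Since $a$ is not central, $T(a)\ne X$. Also by equivariance, if $x\trid a$ or $x^{-1}\trid a$ lies in $T(a)$, then $x\trid T(a)=T(a)$. The claim follows since $X$ is expanding.
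\end{proof}

For $m\in X$ let $\Delta(m)=\{m\}$ if $\delta\le1$, and let $\Delta(m)$ be the set of predecessors of $m$ if $\delta\ge2$. Let $m\in X$ and $a\in\Delta(m)$. To a triple $(y,z,b)\in X^3$ with $b\in\Delta(y)$ we attach the sets
\begin{align*}
A^+&=\{z,\ m\trid y\},&A^-&=\{m\trid z,\ m\trid(y\trid z)\},\\
B^+&=\{z^{-1}\trid m,\ z^{-1}\trid y,\ z^{-1}\trid b\}\setminus\{a\},&B^-&=\{y,\ z\}.
\end{align*}
We call the triple a \textit{candidate} for $(m,a)$ if $A^+\cap A^-=B^+\cap B^-=\emptyset$. The union of the four sets is its \textit{trace}. It has at most nine elements. Let $K=\lfloor d^{1/4}\rfloor$.

\begin{lem}\label{lem:candidates}
For all $m\in X$ and $a\in\Delta(m)$ there are $K$ candidates for $(m,a)$ with pairwise disjoint traces.
\end{lem}

\begin{proof}
It suffices to find, for any $E\subseteq X$ with $\#E\le9K$, a candidate whose trace avoids $E$. We split the proof in three steps.

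\textit{Step 1. The choice of $z$.} If $\delta\le1$, consider the elements $z$ with $z^{-1}\trid m\notin T(m)$. There are at least $\varepsilon d=d^{13/14}$ of them by Lemma~\ref{lem:light}. For these $z$ the pair $(z^{-1}\trid m,m)$ is not heavy. So $z^{-1}\trid m\in E$ for at most $9Kd^{2/3}=O(d^{11/12})$ of them, and we discard those.

If $\delta\ge2$, consider the elements $z$ with $z\trid a=m$. There are more than $d^{2/3}$ of them. We discard those which have a successor in $m^{-1}\trid E$. Their number is at most $9K\delta=O(d^{7/12})$.

In both cases we can choose one of the remaining elements $z$ such that $z\notin E$ and $m\trid z\notin E$. Note that $z$ does not commute with $m$, and that $z^{-1}\trid m$ is equal to $a$ or lies outside $E$.

\textit{Step 2. The choice of $y$ and $b$.} We want $y$ to satisfy
\begin{equation}\label{eq:u}
y\trid z\notin\{z,\ m^{-1}\trid z\}\cup(m^{-1}\trid E).
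\end{equation}
If $\delta\le1$, there are at least $\varepsilon d$ elements $y$ with $y\trid z\notin T(z)$. At most $(9K+1)d^{2/3}$ of them violate \eqref{eq:u}, and we discard those.

If $\delta\ge2$, fix a successor $u$ of $z$ with $u\ne m^{-1}\trid z$. There are more than $d^{2/3}$ elements $y$ with $y\trid z=u$, and they satisfy \eqref{eq:u} by Step~1. We discard those which have a predecessor in $z\trid(E\cup\{z\})$. Their number is at most $(9K+1)\delta$.

In both cases we can choose one of the remaining elements $y$ such that $y\ne z^{-1}\trid m$ and such that none of $y$, $m\trid y$, $z^{-1}\trid y$ lies in $E$. If $\delta\le1$ let $b=y$. If $\delta\ge2$ let $b$ be a predecessor of $y$ with $b\ne z\trid y$.

\textit{Step 3. Verification.} By construction the trace of $(y,z,b)$ avoids $E$. By \eqref{eq:u}, $y$ does not commute with $z$. Hence $y\notin\{z,y\trid z\}$, that is, $m\trid y\notin A^-$. Further, $z\notin A^-$ by \eqref{eq:u} and since $z$ does not commute with $m$. Thus $A^+\cap A^-=\emptyset$.

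Next, $z^{-1}\trid m\notin B^-$ by the choice of $y$ and since $m\ne z$. Also $z^{-1}\trid y\notin B^-$, since $y$ and $z$ do not commute. Finally, if $\delta\ge2$ then $b\notin\{z,z\trid y\}$, that is, $z^{-1}\trid b\notin B^-$. Thus $B^+\cap B^-=\emptyset$.
\end{proof}

\begin{prop}\label{pro:expanding}
If $X$ is expanding, then it carries a relay of width $2^{-10}K$.
\end{prop}

\begin{proof}
For each pair $(m,a)$ fix $K$ candidates as in Lemma~\ref{lem:candidates}. Let $P$ and $M$ be independent, uniformly random subsets of $X$. Consider a triple $(g,m,a)$ with $g\in\Inn X$, $m\in X$ and $a\in\Delta(m)$. We call it \textit{good} if $m\in P$ and $m,a\in gM$. One of the fixed candidates for $(m,a)$ is \textit{successful} for this triple if
\[
A^+\subseteq P,\qquad A^-\cap P=\emptyset,\qquad B^+\subseteq gM,\qquad B^-\cap gM=\emptyset.
\]
For a fixed triple, the set $gM$ is uniformly distributed and independent of $P$. Hence each candidate is successful with probability at least $2^{-9}$. These $K$ events are independent, since the traces are disjoint. By the Chernoff bound, the probability that fewer than $2^{-10}K$ of them occur is at most $\exp(-2^{-12}K)$.

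By Lemma~\ref{lem:order} the number of triples is at most $\exp\big(O(d^{1/14}\log^2d)\big)$. So with probability greater than $7/8$, every triple has at least $2^{-10}K$ successful candidates. Any given triple is good with probability at least $1/8$. We can therefore fix $P$ and $M$ such that a good triple exists and every triple has at least $2^{-10}K$ successful candidates.

Let $\Sigma$ be the set of pairs $(g,m)$ such that $(g,m,a)$ is good for some $a$. For each such pair choose one $a$, and take as steps the pairs $(y,z)$ coming from the successful candidates $(y,z,b)$ for $(g,m,a)$. Conditions (S1) and (S2) hold by the definitions. We have $m\trid b\in\Delta(m\trid y)$, $m\trid y\in P$, and $z^{-1}\trid y,\ z^{-1}\trid b\in gM$. This means that $(mzg,\,m\trid y,\,m\trid b)$ is good, so (S3) holds. Condition (S4) holds because the traces are disjoint.
\end{proof}

\subsection{Permutations with small support}

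\begin{prop}\label{pro:small}
Let $Y$ be a conjugacy class of $\mathbb{S}_N$ whose elements have support of size $s\ge2$. Assume that $R=\lfloor N/35\rfloor-s-1$ is positive. Then $Y$ carries a relay of width $R$.
\end{prop}

\begin{proof}
We identify $\Inn Y$ with the subgroup of $\mathbb{S}_N$ generated by $Y$. Choose maps
\[
\alpha:\{1,\dots,N\}\to\ndZ/5\ndZ,\qquad\beta:\{1,\dots,N\}\to\ndZ/7\ndZ
\]
such that $(\alpha,\beta)$ takes each of its $35$ values at least $\lfloor N/35\rfloor$ times. Call a set of residues \textit{narrow} if it is contained in $\{i,i+1\}$ for some $i$. Let
\[
P=\{y\in Y:\alpha(\supp y)\text{ is narrow}\},\quad
M=\{y\in Y:\beta(\supp y)\text{ is not narrow}\}.
\]
For $g\in\Inn Y$, the \textit{$g$-label} of a point $p$ is $(\alpha(p),\beta(g^{-1}p))$. Thus $y\in gM$ if and only if the second coordinates of the $g$-labels on $\supp y$ do not form a narrow set.

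For $t\ge0$ write $[i,j]_t=(2t+i,\,2t+j)\in\ndZ/5\ndZ\times\ndZ/7\ndZ$. We construct states $(g,m)$ at times $t=0,1,2,\dots$ with the following properties.
\begin{enumerate}
\item[(a)] One point $p$ of $\supp m$ has $g$-label $[0,-1]_t$, and the other points of $\supp m$ have $g$-label $[1,1]_t$.
\item[(b)] Every label is the $g$-label of at least $\lfloor N/35\rfloor-3=R+s-2$ points.
\end{enumerate}
At time $0$ we take $g=1$ and any $m$ satisfying (a). The set $\Sigma$ will consist of all states obtained from this one.

\textit{Step 1. The steps.} Let $(g,m)$ be a state at time $t$, and let $a=m^{-1}(p)$. Let $D$ be a set of $s-1$ points with $g$-label $[2,2]_t$. By (b) there are at least $R$ choices for $D$. Fix a set $D'$ of $s-1$ points with $g$-label $[3,3]_t$. For each $D$ choose $z\in Y$ with support $\{a\}\cup D$, put $b=z(a)$, and choose $y\in Y$ with support $\{b\}\cup D'$. The sets $\supp m$, $D$ and $D'$ are pairwise disjoint, so $m\trid y=y$.

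It is immediate that $m,z\in P$, that $m\in gM$, and that $y,z\notin gM$. For the remaining conditions in (S1) and (S2), observe the following.
\begin{itemize}
\item The support of $m\trid z$ contains $p$ and $b$. Their $\alpha$-values differ by $2$.
\item The support of $m\trid(y\trid z)$ contains $p$ and $y(b)\in D'$. Their $\alpha$-values differ by $3$.
\item The support of $z^{-1}\trid m$ contains $p$ and $z^{-1}(a)\in D$. The second coordinates of their $g$-labels differ by $3$.
\end{itemize}
Hence (S1) and (S2) hold. Different sets $D$ give different elements $z$. The point $a$ is moved by each $z$ and by no $y$. Hence (S4) holds.

\textit{Step 2. The next state.} When $g$ is replaced by $mzg$, each point $v$ receives the second coordinate of the label of $z^{-1}m^{-1}(v)$. Only three labels change:
\[
p:\ [0,-1]_t\mapsto[0,2]_t,\qquad
m(p):\ [1,1]_t\mapsto[1,-1]_t,\qquad
b:\ [2,2]_t\mapsto[2,1]_t.
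\]
Since $[2,1]_t=[0,-1]_{t+1}$ and $[3,3]_t=[1,1]_{t+1}$, the state $(mzg,y)$ satisfies (a) at time $t+1$.

For fixed $i$ and $j$, the sequence $t\mapsto[i,j]_t$ has period $35$ and runs through all labels. So during the first $t$ steps a given label loses at most $3\lceil t/35\rceil$ points and gains at least $3\lfloor t/35\rfloor$ points. This proves (b) at all times, and hence (S3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:racks}]
If $X$ is expanding, apply Proposition~\ref{pro:expanding} and note that $2^{-10}K\ge d^{1/15}$ for large $d$. Otherwise let $Y$ be the quotient given by Lemma~\ref{lem:dichotomy}. Then $s<2\varepsilon N$ and $N>\varepsilon^{-1}=d^{1/14}$. For large $d$ it follows that
\[
\lfloor N/35\rfloor-s-1\ge N/40\ge d^{1/15},
\]
and Proposition~\ref{pro:small} applies.
\end{proof}

\section{Yetter--Drinfeld modules}

We refer to \cite{HS} for the general theory. Let $\fie$ be a field and let $(V,c)$ be a braided vector space. Let $c_i$ denote the action of $c$ on the tensor factors $i$ and $i+1$. The quantum symmetrizers are given by $\mathcal{S}_1=\id$ and
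\begin{equation}\label{eq:sym}
\mathcal{S}_n=(\mathcal{S}_{n-1}\otimes\id)\sum_{j=1}^nc_{n-1}c_{n-2}\cdots c_j,
\end{equation}
where the summand for $j=n$ is the identity. The dimension of $\NA_n(V)$ is the rank of $\mathcal{S}_n$. We say that $\NA(V)$ has \textit{exponential growth} if $\limsup_n(\dim\NA_n(V))^{1/n}>1$, and \textit{subexponential growth} otherwise.

\subsection{Relays and growth}

A braided vector space is \textit{$X$-graded} if $V=\bigoplus_{x\in X}V_x$, where all $V_x$ are nonzero and
\[
c(V_x\otimes V_y)=V_{x\trid y}\otimes V_x\qquad\text{for all }x,y\in X.
\]
Every Yetter--Drinfeld module with support $X$ is an example. If $Y$ is a quotient of $X$, then an $X$-graded braided vector space becomes $Y$-graded by taking sums over the fibers.

For $w\in X^n$ let $V_w=V_{w_1}\otimes\cdots\otimes V_{w_n}$. The $j$-th summand in \eqref{eq:sym} maps $V_w$ bijectively onto $V_{w'}\otimes V_{w_j}$, where $w'$ is the word \eqref{eq:remove}. Hence the $n!$ terms of $\mathcal{S}_n$ correspond to the readings of $w$. A reading with output $(a_1,\dots,a_n)$ gives a bijection $V_w\to V_{(a_n,\dots,a_1)}$.

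\begin{prop}\label{pro:growth}
Assume that $X$ carries a relay of width $R$. Let $V$ be an $X$-graded braided vector space. Then $\dim\NA_{2n+1}(V)\ge R^n$ for all $n\ge0$.
\end{prop}

\begin{proof}
Fix a state. At least $R^n$ paths of length $n$ start there. For two such paths $\pi$ and $\rho$, consider the component of $\mathcal{S}_{2n+1}$ from $V_{w(\rho)}$ to the summand indexed by the reverse of $s(\pi)$. By Lemma~\ref{lem:unique} it is bijective if $\pi=\rho$, and zero otherwise. Hence $\mathcal{S}_{2n+1}$ has rank at least $R^n$.
\end{proof}

Theorem~\ref{thm:racks} and Proposition~\ref{pro:growth} give the following.

\begin{thm}\label{thm:growth}
Let $G$ be a group and let $X$ be a finite conjugacy class which generates $G$. Assume that $d=\#X>C_0$. Let $V$ be an $X$-graded braided vector space over any field. Then
\[
\dim\NA_{2n+1}(V)\ge d^{\,n/15}\qquad\text{for all }n\ge0.
\]
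\end{thm}

\subsection{Scalar multiples of a braiding}

A fixed conjugacy class supports infinitely many irreducible modules, because a braiding can be multiplied by a scalar. We now show that almost all scalars give exponential growth. In this subsection $\fie$ is algebraically closed.

\begin{lem}\label{lem:diagonal}
Let $U$ be a finite-dimensional vector space, let $h\in\mathrm{GL}(U)$, and let $c(u\otimes u')=hu'\otimes u$. Assume that $h$ has an eigenvalue $q$ of algebraic multiplicity at least $6$, and that $q^2\ne1$. Then $\NA(U)$ has exponential growth.
\end{lem}

\begin{proof}
We may replace $U$ by a six-dimensional $h$-stable subspace on which $h-q$ is nilpotent. An $h$-stable complete flag of $U$ induces a filtration of $U^{\otimes n}$ which is preserved by $\mathcal{S}_n$. Passing to the associated graded map does not increase the rank. So we may assume that $h=q\,\id$.

Choose a basis $\{e_1,e_2\}\cup F_1\cup F_2$ of $U$ with $\#F_1=\#F_2=2$. For each basis vector $v$ there is a skew-derivation $\partial_v$ of $\NA(U)$ which is $1$ on $v$, vanishes on the other basis vectors, and satisfies
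\[
\partial_v(ab)=a\,\partial_v(b)+q^n\partial_v(a)\,b\qquad\text{for }b\in\NA_n(U).
\]
For $i\in\{1,2\}$ and $f\in F_i$ let
\[
u_f=e_{3-i}f-qfe_{3-i},\qquad D_f=\partial_{e_i}\partial_f-q\,\partial_f\partial_{e_i}.
\]
Then $\partial_f(u_f)=(1-q^2)e_{3-i}$, and all other $\partial_v$ annihilate $u_f$. Moreover,
\begin{equation}\label{eq:D}
D_f(ab)=aD_f(b)+q^{2n}D_f(a)\,b+(1-q^2)q^{n-1}\partial_{e_i}(a)\,\partial_f(b)
\end{equation}
for $b\in\NA_n(U)$.

Let $A$ be the subalgebra generated by the four elements $u_f$, and let $J$ be the right ideal of $\NA(U)$ generated by them. The maps $\partial_{e_1}$, $\partial_{e_2}$ and $D_f$ annihilate the generators of $A$. By \eqref{eq:D} they annihilate $A$, and $D_f(J)\subseteq J$. Let $f,f'\in F_i$ and let $b\in A$ be homogeneous. Then \eqref{eq:D} gives
\[
D_f(e_iu_{f'}b)\equiv\kappa\,\delta_{f,f'}\,e_{3-i}\,b\pmod J
\]
with $\kappa\ne0$.

Consider the $2^n$ elements $e_1u_{f_1}\cdots u_{f_n}$, where $f_k\in F_1$ for odd $k$ and $f_k\in F_2$ for even $k$. Modulo $J$, the map $D_{f_n}\cdots D_{f_1}$ sends $e_1u_{f_1}\cdots u_{f_n}$ to a nonzero multiple of $e_1$ or $e_2$, and sends the other elements to zero. Since $J\cap U=0$, the $2^n$ elements are linearly independent.
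\end{proof}

Let $X$ be a finite conjugacy class which generates a group, and assume that $d=\#X>1$. Then $d\ge3$. Let $G_X$ be the enveloping group of $X$. It is $\ndZ$-graded with $X$ in degree one, and it contains $X$ as a conjugacy class. Let $r$ be the order of the elements of $X$ in $\Inn X$. By \cite[\S2.2]{GHV}, the element $x^r\in G_X$ is central and independent of $x\in X$, and $G_X/\langle x^r\rangle$ is finite.

\begin{prop}\label{pro:scalars}
Let $V$ be a finite-dimensional Yetter--Drinfeld module over $G_X$ with support $X$ and braiding $c$. Let $L=4r+1$. For all $\lambda\in\fie^\times$, with at most $L^2\big((\dim V)^L+2\big)$ exceptions, $\NA(V,\lambda c)$ has exponential growth.
\end{prop}

\begin{proof}
The braiding $\lambda c$ arises by multiplying the action of each $g\in G_X$ by $\lambda^{\deg g}$. The determinant of the symmetrizer $\mathcal{S}_L$ for $\lambda c$ is a polynomial in $\lambda$ with constant term $1$ and degree at most $L^2(\dim V)^L$. We exclude its roots, so that $\mathcal{S}_L$ is bijective.

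Fix $x\in X$ and let
\[
U_0=\bigoplus_{u\in X\setminus\{x\}}V_u^{\otimes r},\qquad U=U_0^{\otimes4}\otimes V_x\subseteq V^{\otimes L}.
\]
Thus $U$ is the sum of the spaces $V_w$, where $w$ consists of four strings, each made of $r$ equal letters different from $x$, followed by the letter $x$. We call such a word a \textit{block}. The space $U$ is $x$-stable and homogeneous of degree $h=x^L$. So it is a braided vector space with braiding $u\otimes u'\mapsto hu'\otimes u$. We claim that
\begin{equation}\label{eq:sub}
\dim\NA_{Ln}(V,\lambda c)\ge\dim\NA_n(U).
\end{equation}

We have $\mathcal{S}_{Ln}=\mathrm{Sh}\circ\mathcal{S}_L^{\otimes n}$, where $\mathrm{Sh}$ is the sum over the shuffles of $n$ words of length $L$. These shuffles correspond to the readings in which the letters of each of the $n$ words are removed from right to left. The maps $\mathcal{S}_{Ln}$ and $\mathrm{Sh}$ have the same rank. We compute the component of $\mathrm{Sh}$ from $U^{\otimes n}$ to $U^{\otimes n}$.

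Consider such a reading of a concatenation of $n$ blocks, whose reversed output is again a concatenation of blocks. The first letter removed is the last letter $x$ of some block, say of the $j$-th. Each of the next $4r$ letters of the output is an element $u\ne x$. Assume that all previous letters came from the $j$-th block. When $u$ is to be removed, the blocks to the left end in $x$. The blocks to the right end in $u^i\trid x$ for some $i$, since $r$-th powers act trivially on $X$. Neither letter is equal to $u$. Therefore $u$ also comes from the $j$-th block.

So the first $L$ removals delete the $j$-th block and act by $h$ on the blocks to its right, which remain blocks. By induction, the readings under consideration are exactly those which remove one whole block after another. Hence the component of $\mathrm{Sh}$ in question is the $n$-th symmetrizer of $U$. This proves \eqref{eq:sub}.

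Since $\dim U_0\ge2$, the element $h$ has two eigenvalues $\mu,\nu$ on $U_0$, counted with multiplicity. The eigenvalue $\mu^2\nu^2$ on $U_0^{\otimes4}$ has multiplicity at least $6$. Hence $h$ has an eigenvalue $q=\lambda^{L^2}q_0$ on $U$ of multiplicity at least $6$, where $q_0\ne0$ does not depend on $\lambda$. We exclude the at most $2L^2$ values of $\lambda$ with $q^2=1$, and apply Lemma~\ref{lem:diagonal}.
\end{proof}

\subsection{Elementary Nichols algebras}

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that the following hold over every algebraically closed field $\fie$.
\begin{enumerate}
\item Every elementary Yetter--Drinfeld module $V$ with $\dim V>C$ has a Nichols algebra of exponential growth.
\item Up to isomorphism of braided vector spaces, there are at most $C$ elementary Yetter--Drinfeld modules $V$, over all groups together, such that $\dim V>1$ and $\NA(V)$ has subexponential growth.
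\end{enumerate}
In particular, at most $C$ elementary Nichols algebras of rank greater than one over $\fie$ are finite-dimensional or have finite Gelfand--Kirillov dimension.
\end{thm}

\begin{proof}
Let $V$ be elementary over $G$ with $\dim V>1$, and assume that $\NA(V)$ has subexponential growth. The support $X$ of $V$ is a finite conjugacy class which generates $G$. It has more than one element, since otherwise $G$ is cyclic and $\dim V=1$. By Theorem~\ref{thm:growth}, $\#X\le C_0$. So the rack $X$ belongs to a finite list which does not depend on $\fie$.

Through the canonical map $G_X\to G$, we regard $V$ as an irreducible Yetter--Drinfeld module over $G_X$ with the same braiding. Fix $x\in X$. Then $V$ is induced from an irreducible representation $\rho$ of the centralizer $C_{G_X}(x)$. By Schur's lemma, $x^r$ acts as $\lambda^r$ for some $\lambda\in\fie^\times$. The representation $\rho_0:g\mapsto\lambda^{-\deg g}\rho(g)$ factors through the finite group $C_{G_X}(x)/\langle x^r\rangle$.

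The order of this group depends only on $X$. It bounds both the degree of $\rho_0$ and the number of possibilities for $\rho_0$. This proves (1). The braiding of $V$ is $\lambda$ times the braiding of the module induced from $\rho_0$. By Proposition~\ref{pro:scalars}, the number of possibilities for $\lambda$ is bounded in terms of $X$ and the degree of $\rho_0$. This proves (2).
\end{proof}

The Hilbert series does not change under field extensions, so part (1) holds over every field. For finite-dimensional Nichols algebras, the irreducibility assumption can also be removed from the bound on the support. We use the following consequence of the lists in \cite{HV2,HV3}, which are valid over any field. Consider a braid-indecomposable tuple of at least two finite-dimensional absolutely irreducible Yetter--Drinfeld modules over a nonabelian group generated by their supports. If its Nichols algebra is finite-dimensional, then each support has at most four elements.

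\begin{cor}
Let $V$ be a Yetter--Drinfeld module over a group $G$ and an arbitrary field. Assume that the support of $V$ generates $G$ and that $\NA(V)$ is finite-dimensional. Then every conjugacy class in the support of $V$ has at most $\max(C_0,4)$ elements.
\end{cor}

\begin{proof}
Extend scalars to an algebraic closure and replace $V$ by the direct sum of its composition factors. This preserves the support and does not increase the rank of any symmetrizer. Partition the irreducible summands into braid-indecomposable components. Since $c^2=\id$ between different components, the support of one component commutes with the supports of the others and acts by scalars on each of their homogeneous subspaces. Hence each summand remains irreducible over the subgroup generated by the support of its own component. For a component with one summand, apply Theorem~\ref{thm:growth}. For a component with several summands, either this subgroup is abelian and the classes are singletons, or the result just quoted applies.
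\end{proof}

\section{An example}

The constant $C_0$ comes from the union bound in Proposition~\ref{pro:expanding}. Relays themselves exist on very small racks.

\begin{example}
Let $n\ge7$ and let $X=\ndZ/n\ndZ$ be the dihedral rack, with $a\trid b=2a-b$. Let $P=\{0,1,-1\}$ and $M=\{1,-1,-3\}$, and let $\tau$ be the translation by $2$.

At the state $(\id,1)$ take the step $(y,z)=(3,0)$. Here $m\trid z=2$, $m\trid(y\trid z)=-4$ and $z^{-1}\trid m=-1$. The step leads to $(\tau,-1)$, and $\tau M=\{3,1,-1\}$. At this state take the step $(y,z)=(-3,0)$. Here $m\trid z=-2$, $m\trid(y\trid z)=4$ and $z^{-1}\trid m=1$, and the step leads back to $(\id,1)$.

This is a relay of width $1$. By Proposition~\ref{pro:growth}, every $X$-graded braided vector space over any field has an infinite-dimensional Nichols algebra.
\end{example}

\begin{thebibliography}{99}

\bibitem{FK6}
N.~Andruskiewitsch, I.~Angiono, I.~Heckenberger, S.~Lentner, C.~Reiher and L.~Vendramin,
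\textit{Higher Fomin--Kirillov algebras are infinite-dimensional}, arXiv:2610.10144.

\bibitem{AC}
N.~Andruskiewitsch and G.~Carnovale,
\textit{Hopf algebras over Chevalley groups}, arXiv:2603.12428.

\bibitem{AFGV}
N.~Andruskiewitsch, F.~Fantino, M.~Gra\~na and L.~Vendramin,
\textit{Finite-dimensional pointed Hopf algebras with alternating groups are trivial}, Ann. Mat. Pura Appl. \textbf{190} (2011), 225--245.

\bibitem{AHV}
N.~Andruskiewitsch, I.~Heckenberger and L.~Vendramin,
\textit{Pointed Hopf algebras of odd dimension and Nichols algebras over solvable groups}, arXiv:2411.02304.

\bibitem{AS}
N.~Andruskiewitsch and H.-J.~Schneider,
\textit{Lifting of quantum linear spaces and pointed Hopf algebras of order $p^3$}, J. Algebra \textbf{209} (1998), 658--691.

\bibitem{GHV}
M.~Gra\~na, I.~Heckenberger and L.~Vendramin,
\textit{Nichols algebras of group type with many quadratic relations}, Adv. Math. \textbf{227} (2011), 1956--1989.

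\bibitem{GVV}
B.~Greenfeld, L.~Vendramin and S.~Venkatesh,
\textit{Point modules of Nichols algebras over non-abelian groups}, arXiv:2608.03595.

\bibitem{HLV1}
I.~Heckenberger, A.~Lochmann and L.~Vendramin,
\textit{Braided racks, Hurwitz actions and Nichols algebras with many cubic relations}, Transform. Groups \textbf{17} (2012), 157--194.

\bibitem{HLV2}
I.~Heckenberger, A.~Lochmann and L.~Vendramin,
\textit{Nichols algebras with many cubic relations}, Trans. Amer. Math. Soc. \textbf{367} (2015), 6315--6356.

\bibitem{HMV}
I.~Heckenberger, E.~Meir and L.~Vendramin,
\textit{Finite-dimensional Nichols algebras of simple Yetter--Drinfeld modules (over groups) of prime dimension}, Adv. Math. \textbf{444} (2024).

\bibitem{HS}
I.~Heckenberger and H.-J.~Schneider,
\textit{Hopf algebras and root systems}, Math. Surveys Monogr. 247, Amer. Math. Soc., 2020.

\bibitem{HV2}
I.~Heckenberger and L.~Vendramin,
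\textit{The classification of Nichols algebras over groups with finite root system of rank two}, J. Eur. Math. Soc. \textbf{19} (2017), 1977--2017.

\bibitem{HV3}
I.~Heckenberger and L.~Vendramin,
\textit{The classification of Nichols algebras of semisimple Yetter--Drinfeld modules over non-abelian groups}, J. Eur. Math. Soc. \textbf{19} (2017), 299--356.

\bibitem{LS}
M.~W.~Liebeck and J.~Saxl,
\textit{Minimal degrees of primitive permutation groups, with an application to monodromy groups of covers of Riemann surfaces}, Proc. London Math. Soc. (3) \textbf{63} (1991), 266--314.

\bibitem{Ro}
M.~Rosso,
\textit{Lyndon words and universal $R$-matrices}, lecture at MSRI, 1999.

\end{thebibliography}

\end{document}
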